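\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\dimnuc}{\dim_{\operatorname{nuc}}}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\vb}{vb}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\id}{id}
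\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Nuclear Dimension and Decomposition Rank for Virtually Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable virtually nilpotent group. We prove that the nuclear dimension and the decomposition rank of $C^*(G)$ both equal the virtual first Betti number of $G$. For finitely generated $G$ we also determine both dimensions for the twisted group $C^*$-algebras of $G$ and for the quotients of $C^*(G)$. The main tool is a gluing theorem for $C(X)$-algebras in which $\ZZ$-stable fibers absorb the dimension of the base. Finally, we show that the formula fails for polycyclic groups, by an arbitrarily large amount.
\end{abstract}

\maketitle

\section{Introduction}

When a group $C^*$-algebra has finite nuclear dimension, one would like to know which invariant of the group this number is. Chan, Lippert, Moutzouris and Weld answered the question for finitely generated virtually abelian groups: it is the Hirsch length $h(G)$ \cite{CLMW25}. For larger classes of groups the known estimates are also expressed through $h(G)$, and Eckhardt and Wu conjecture that a finitely generated elementary amenable group has finite Hirsch length exactly when its $C^*$-algebra has finite nuclear dimension \cite{EW24}.

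This article answers the question for all countable virtually nilpotent groups. The relevant invariant turns out to be the \emph{virtual first Betti number}
\[\vb(G):=\sup\{b_1(H)\colon [G:H]<\infty\},\qquad b_1(H):=\dim_\Q(H_{ab}\otimes\Q).\]
It agrees with $h(G)$ for virtually abelian groups and is usually much smaller. We write $\dr$ for the decomposition rank.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thmA}
Let $G$ be a countable virtually nilpotent group and $N\leq G$ a nilpotent subgroup of finite index. Then
\[\dimnuc C^*(G)=\dr C^*(G)=\vb(G)=b_1(N).\]
\end{mainthm}

For finitely generated nilpotent groups, finiteness of the nuclear dimension is due to Eckhardt and McKenney \cite{EM18}. Eckhardt, Gillaspy and McKenney then obtained $\dr C^*(G)\leq 2\cdot h(G)!-1$ for finitely generated virtually nilpotent groups \cite{EGM19}. To our knowledge the exact value was not known even for the discrete Heisenberg group. There Carri\'on's estimate for $C(X)$-algebras \cite{Car11} gives the bound $5$, and Theorem \ref{thmA} gives the value $2$.

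Our second result allows a cocycle. Here $\ZZ$ is the Jiang--Su algebra.

\begin{mainthm}[Theorem \ref{thm:twisted}]\label{thmB}
Let $G$ be a finitely generated virtually nilpotent group and $\sigma\in Z^2(G,\T)$. If $[\sigma]\in H^2(G,\T)$ has finite order, then $\dimnuc C^*(G,\sigma)=\dr C^*(G,\sigma)=\vb(G)$. Otherwise $C^*(G,\sigma)$ is $\ZZ$-stable, and both dimensions equal $1$ unless it is AF.
\end{mainthm}

Glebe, Karmakar and Moutzouris proved the first case for virtually abelian groups \cite{GKM26}. They suspected that the value $h(G)$ occurs only in that case and verified this for $\Z^r$; Corollary \ref{cor:hirsch} confirms it in general. In the second case, $\ZZ$-stability for nilpotent groups is due to Enstad and Vilalta \cite{EV25}, and simple twisted algebras are studied in \cite{Oml26}. A recent preprint \cite{OAI26} shows that $\dimnuc(A\otimes\ZZ)\leq1$ for every separable nuclear $A$, and that finite nuclear dimension implies $\ZZ$-stability in the absence of elementary subquotients. Together with \cite{EGM19}, this also yields the second case of Theorem \ref{thmB}, apart from the decomposition rank. It does not apply to $C^*(G)$, which has a character, and we do not use it.

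The difficulty in Theorem \ref{thmA} is that $C^*(G)$ mixes subhomogeneous and $\ZZ$-stable behavior. For the Heisenberg group, rational and irrational rotation algebras both occur as fibers over dense subsets of the circle. The following theorem handles such mixtures without loss.

\begin{mainthm}[Theorem \ref{thm:gluingX}]\label{thmC}
Let $X$ be a finite-dimensional compact metrizable space, $A$ a separable unital $C(X)$-algebra, and $d\geq1$. Suppose that every fiber has decomposition rank at most $d$, and that all but countably many fibers are $\ZZ$-stable with decomposition rank at most $1$. Then $\dr A\leq d$.
\end{mainthm}

Dimension reduction for nonsimple $\ZZ$-stable algebras goes back to Tikuisis and Winter \cite{TiW14}; see also \cite{ENST20}. Our proof borrows from \cite{SWW15,BBSTWW19} the splitting $1=k+(1-k)$, with $k\in\ZZ$ of full spectrum. The reuse of colors across a transition region is in the spirit of Brake and Winter \cite{BW19}, and Lemma \ref{lem:split} is modeled on the saturated union of covers in asymptotic dimension \cite{BD08}.

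It is natural to hope that Theorem \ref{thmA} holds for all virtually polycyclic groups. We end by showing that it does not: there are polycyclic groups with $\vb(G)=1$ whose $C^*$-algebras have arbitrarily large nuclear dimension (Proposition \ref{prop:polycyclic}).

\section{Preliminaries}

Groups are countable and discrete. We allow the zero $C^*$-algebra, which counts as unital, $\ZZ$-stable and of decomposition rank $0$. Finite-dimensional representations are always nonzero. We write $\her(c)=\overline{cCc}$ for $c\in C_+$, and $C_\infty=\ell^\infty(C)/c_0(C)$, which contains $C$ as the constant sequences. The abbreviations c.p.c.\ and u.c.p.\ stand for completely positive contractive and unital completely positive.

\subsection{Order zero maps and dimension.}
A completely positive map has \emph{order zero} if it preserves orthogonality of positive elements. If $E$ is unital and $\varphi\colon E\to C$ is c.p.c.\ of order zero, then $\varphi(w)=\varphi(1)\pi(w)$ for a $*$-homomorphism $\pi\colon E\to C^{**}$ whose range commutes with $\varphi(1)$ \cite{WZ09}. In particular, $\ker\varphi$ is an ideal, $|\varphi(w)|=\varphi(|w|)$ for self-adjoint $w$, and $f(\varphi(1))\pi(\cdot)$ is an order zero map into $C$ for $f\in C_0((0,1])_+$. If $E$ is finite-dimensional, c.p.c.\ order zero maps on $E$ lift to c.p.c.\ order zero maps along any surjective $*$-homomorphism \cite{Lor97,KW04}.

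Recall that $\dr A\leq d$ if $\id_A$ is a point-norm limit of compositions $\varphi\psi$ of c.p.c.\ maps through finite-dimensional algebras $E_0\oplus\dots\oplus E_d$, where each $\varphi|_{E_i}$ has order zero. The indices $i$ are called \emph{colors}. For $\dimnuc$, only the restrictions $\varphi|_{E_i}$ need be contractive, so $\dimnuc\leq\dr$. We use the following facts from \cite{KW04,WZ10}, for separable algebras. Neither dimension increases on passing to quotients or hereditary subalgebras, and neither changes on passing to matrices. Both take the maximum on finite direct sums, and a common bound passes to inductive limits. Both equal $\dim X$ on $C(X)$, and each vanishes exactly on AF algebras.

\begin{defn}
Let $A$ be unital. A \emph{triple} $(E,\psi,\varphi)$ \emph{from $A$ to $C$} consists of a finite-dimensional $C^*$-algebra $E$, a u.c.p.\ map $\psi\colon A\to E$, and a c.p.c.\ order zero map $\varphi\colon E\to C$.
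\end{defn}

The next lemma is standard; compare \cite[Sections 3 and 5]{KW04}.

\begin{lemma}\label{lem:triples}
For a unital $C^*$-algebra $A$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\dr A\leq d$.
\item[(ii)] For all finite $F\subseteq A$ and $\delta>0$ there are triples $(E_i,\psi_i,\varphi_i)_{i=0}^d$ from $A$ to $A$ with $\|\sum_i\varphi_i(1)-1\|<\delta$ and $\|\varphi_i\psi_i(a)-a\varphi_i(1)\|<\delta$ for $a\in F$.
\item[(iii)] For all finite $F\subseteq A$ and $\varepsilon>0$ there are triples $(E_i,\psi_i,\varphi_i)_{i=0}^d$ from $A$ to $A$ with $\|\sum_i\varphi_i\psi_i(a)-a\|<\varepsilon$ for $a\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (i) and take a net of approximations $\varphi\psi\to\id_A$. Since $0\leq\varphi(1-\psi(1))\leq1-\varphi\psi(1)\to0$, we may make $\psi$ unital by adding $f(\cdot)(1-\psi(1))$ for a state $f$. Then $\varphi(1)\to1$. For $b=\psi(a)$ we have
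\[0\leq\varphi(bb^*)-\varphi(b)\varphi(b)^*\leq\varphi\psi(aa^*)-\varphi\psi(a)\varphi\psi(a)^*\to0.\]
Stinespring's theorem gives $\|\varphi(bw)-\varphi(b)\varphi(w)\|\leq\|\varphi(bb^*)-\varphi(b)\varphi(b)^*\|^{1/2}\|w\|$. Taking $w=1_{E_i}$ proves (ii). Clearly (ii) implies (iii). For (iii)$\Rightarrow$(i), include $1$ in $F$ and divide the $\varphi_i$ by $1+\varepsilon$.
\end{proof}

\subsection{Irreducible representations and subhomogeneous $C^*$-algebras.}
Let $\Prim_n(A)$ be the space of kernels of $n$-dimensional irreducible representations of $A$. With $\dim\varnothing=-1$, put
\[\fd(A):=\sup_n\dim\Prim_n(A).\]

\begin{thm}[\cite{Win04,WZ10}]\label{thm:winter}
If $A\neq0$ is separable and subhomogeneous, then $\dimnuc A=\dr A=\fd(A)$.
\end{thm}

Apply this to the largest quotient of a separable algebra $A$ whose irreducible representations have dimension at most $n$, and let $n$ grow. It follows that $\fd(A)\leq\dimnuc A$, and that $\fd$ does not increase on passing to quotients. It is also unchanged on passing to matrices.

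\subsection{The Jiang--Su algebra.}\label{subsec:Z}
The algebra $\ZZ$ is simple and unital, has a unique tracial state $\tau$, and satisfies $\ZZ\otimes\ZZ\cong\ZZ$ \cite{JS99}. It has stable rank one and strict comparison \cite{Ror04}, and it contains positive contractions with spectrum $[0,1]$. There are c.p.c.\ order zero maps $\Phi_n\colon M_n\to\ZZ$ with $\tau(\Phi_n(1))\to1$ \cite{RW10}. If $B$ is separable, unital and $\ZZ$-stable, there are isomorphisms $\alpha_n\colon B\otimes\ZZ\to B$ with $\alpha_n(b\otimes1)\to b$ for all $b\in B$ \cite[Theorem 2.2]{ToW07}.

\begin{defn}
A separable unital $C^*$-algebra has \emph{property (Z)} if it is $\ZZ$-stable and has decomposition rank at most $1$.
\end{defn}

\begin{thm}[\cite{Win10} and {\cite[Corollary C]{CETWW21}}]\label{thm:simple}
Every simple, separable, unital, infinite-dimensional $C^*$-algebra of finite decomposition rank has property (Z).
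\end{thm}

We also need a theorem of Ciuperca and Elliott \cite{CE08} (see also \cite{RS10}). Let $a,b$ be positive contractions in a unital algebra of stable rank one. If the Cuntz subequivalences $(a-s-r)_+\precsim(b-s)_+$ and $(b-s-r)_+\precsim(a-s)_+$ hold for all $s>0$, then the unitary orbits of $a$ and $b$ are at distance at most $8r$.

\begin{lemma}\label{lem:orbits}
Let $k,k_n\in\ZZ$ be positive contractions such that $k$ has spectrum $[0,1]$ and $\tau(k_n^p)\to\tau(k^p)$ for all $p\geq1$. Then there are unitaries $w_n\in\ZZ$ with $w_nk_nw_n^*\to k$.
\end{lemma}

\begin{proof}
The spectral distributions $\mu_n$ of $k_n$ converge weakly, hence in the L\'evy metric, to the distribution $\mu$ of $k$. Fix $r\in(0,1)$. As $\mu$ has full support, there is $\theta\in(0,r/2)$ with $\mu((s,s+r/2])>\theta$ for all $s\in[0,1-r/2]$. For large $n$ and all $s\in(0,1-r)$,
\[\mu_n((s+r,1])\leq\mu((s+\tfrac r2,1])+\theta<\mu((s,1]),\qquad \mu((s+r,1])<\mu((s+\tfrac r2,1])-\theta\leq\mu_n((s,1]).\]
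Strict comparison gives the required subequivalences for $s<1-r$, and they are trivial for $s\geq1-r$.
\end{proof}

\subsection{$C(X)$-algebras.}
A unital $C(X)$-algebra is a unital $C^*$-algebra $A$ with a unital $*$-homomorphism from $C(X)$ to its center. The \emph{fiber} $A_x$ is the quotient of $A$ by the ideal generated by $C_0(X\setminus\{x\})$. For $a\in A$ the function $x\mapsto\|a_x\|$ is upper semicontinuous, with maximum $\|a\|$. For closed $J\subseteq X$, let $A_J$ be the quotient of $A$ with norm $\max_{x\in J}\|a_x\|$.

Central self-adjoint elements $t_1,\dots,t_m\in A$ make $A$ an algebra over their joint spectrum in $\R^m$. We put $A_x=0$ for $x$ outside this set.

\begin{thm}[{\cite[Theorem 4.6]{HRW07}}]\label{thm:HRW}
A separable unital $C(X)$-algebra over a finite-dimensional compact metrizable space is $\ZZ$-stable if all of its fibers are.
\end{thm}

\subsection{Virtually nilpotent groups.}
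Passing to a subgroup of finite index cannot decrease $b_1$. So $\vb$ is unchanged on passing to such subgroups, and it does not increase on passing to quotients. A finitely generated virtually nilpotent group is residually finite and has a torsion-free nilpotent normal subgroup of finite index \cite{Seg83}.

\begin{lemma}\label{lem:vb}
Let $G$ have a nilpotent subgroup $N$ of finite index.
\begin{enumerate}
\item[(i)] $\vb(G)=b_1(N)$, and this number is unchanged by a finite central extension of $G$.
\item[(ii)] If $\vb(G)<\infty$, then $G$ is an increasing union of finitely generated subgroups $G_n$ with $\vb(G_n)=\vb(G)$. If $\vb(G)=0$, then $G$ is locally finite.
\item[(iii)] If $G$ is finitely generated, then $\vb(G)\leq h(G)$, with equality exactly when $G$ is virtually abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the rational Mal'cev Lie algebra of $N$ modulo its torsion subgroup (see \cite[Chapters 9 and 10]{Khu98}). Then $N_{ab}\otimes\Q=\mathfrak n/[\mathfrak n,\mathfrak n]$ and $h(G)=\dim\mathfrak n$. Subgroups of finite index in $N$ and finite central extensions of $N$ have the same Lie algebra, which gives (i) and (iii). A subalgebra of $\mathfrak n$ that maps onto $\mathfrak n/[\mathfrak n,\mathfrak n]$ equals $\mathfrak n$. So in (ii) it suffices to choose $G_1$ such that $G_1\cap N$ spans $N_{ab}\otimes\Q$. If $\vb(G)=0$, then $\mathfrak n=0$ and $N$ is a nilpotent torsion group, hence locally finite.
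\end{proof}

\subsection{Group $C^*$-algebras.}
For a normalized cocycle $\sigma\in Z^2(G,\T)$, the algebra $C^*(G,\sigma)$ is universal for unitaries $u_g$ with $u_gu_{g'}=\sigma(g,g')u_{gg'}$. We use three known results.

\begin{thm}\label{thm:known}
Let $G$ be a finitely generated virtually nilpotent group.
\begin{enumerate}
\item[(i)] $\dr C^*(G)<\infty$ \cite{EGM19}.
\item[(ii)] If $G$ is virtually abelian, then $C^*(G)$ is subhomogeneous and $\dimnuc C^*(G)\leq h(G)$ \cite{BL24,CLMW25}.
\item[(iii)] If $G$ is torsion-free nilpotent and $\chi$ is a faithful character of its center $Z(G)$, then the quotient of $C^*(G)$ by the relations $u_z=\chi(z)$, $z\in Z(G)$, is simple \cite{Pac89}.
\end{enumerate}
\end{thm}

Part (iii) is a case of Packer's theorem that a twisted group $C^*$-algebra of a nilpotent group is simple when no nontrivial regular element has a finite conjugacy class. Indeed, in the torsion-free nilpotent group $G/Z(G)$ only central elements have finite conjugacy classes. A nontrivial central element $gZ(G)$ is not regular, since $\chi([g,g'])\neq1$ for some $g'$.

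\begin{lemma}\label{lem:twist}
Let $G$ be finitely generated and virtually nilpotent, and let $\sigma\in Z^2(G,\T)$. Then $C^*(G,\sigma)$ is a quotient of $C^*(\widetilde G)$ for some finitely generated virtually nilpotent group $\widetilde G$. It has a finite-dimensional representation if and only if $[\sigma]$ has finite order, and in that case one can arrange $\vb(\widetilde G)=\vb(G)$.
\end{lemma}

\begin{proof}
The unitaries $u_g$, for $g$ in a finite generating set, generate a central extension $\widetilde G$ of $G$. This proves the first statement. If there is an $n$-dimensional representation, taking determinants shows that $\sigma^n$ is a coboundary.

Conversely, if $[\sigma]$ has order $n$, we may assume that $\sigma$ takes values in the group $\mu_n$ of $n$th roots of unity, because $\T$ is divisible. Take $\widetilde G=\{\zeta u_g\colon\zeta\in\mu_n,\ g\in G\}$. Then $\vb(\widetilde G)=\vb(G)$ by Lemma \ref{lem:vb}. By residual finiteness, $\mu_n$ embeds in a finite quotient of $\widetilde G$. Inducing the character $\mu_n\hookrightarrow\T$ to that quotient gives a finite-dimensional representation of $C^*(G,\sigma)$.
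\end{proof}

\section{Results on Approximations with One Color}\label{sec:onecolor}

Throughout this section, $A$ is a unital $C^*$-algebra and $F=F^*\subseteq A$ is a finite set of contractions containing $1$. An \emph{$A$-algebra} is a unital $C^*$-algebra $C$ with a unital $*$-homomorphism $A\to C$, which we suppress from the notation. For $\eta>0$ and $r\in[0,1]$, put
\[g_\eta(r):=1/\max\{r,\eta\},\qquad e_\eta(r):=rg_\eta(r)=\min\{r/\eta,1\}.\]

\subsection{The defect of a positive element.}

\begin{defn}
The \emph{defect} of a positive contraction $c$ in an $A$-algebra $C$ is
\[\Delta(c):=\inf\ \max_{a\in F}\|\varphi\psi(a)-ac\|,\]
where the infimum is over all triples $(E,\psi,\varphi)$ from $A$ to $C$. A triple is \emph{$\delta$-accurate} if $\|\varphi\psi(a)-a\varphi(1)\|\leq\delta$ for all $a\in F$.
\end{defn}

Clearly $\Delta(c)\leq1$ and $|\Delta(c)-\Delta(c')|\leq\|c-c'\|$. To control the defect of a sum we need a perturbation lemma of a familiar kind (compare \cite{KW04,RS10}). Its bound must not depend on $E$.

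\begin{lemma}\label{lem:move}
Let $E$ be finite-dimensional, $\varphi\colon E\to C$ c.p.c.\ of order zero, and $c\in C$ a positive contraction with $\|\varphi(1)-c\|\leq\delta$, where $0<\delta\leq1$. Then there is a c.p.c.\ order zero map $\varphi'\colon E\to\her(c)$ with $\|\varphi'-\varphi\|\leq6\delta^{1/2}$.
\end{lemma}

\begin{proof}
Write $\varphi=u\pi(\cdot)$ with $u=\varphi(1)$. Put $\eta=3\delta^{1/2}$, $b=(u-\eta)_+$ and $e=e_\delta(c)$. Then $\|(1-e)u\|\leq2\delta$. So the support projection $P$ of $b$ satisfies $\|(1-e)P\|\leq\kappa:=2\delta/\eta<1$. For $z=eb^{1/2}$ it follows that
\[\|z-b^{1/2}\|\leq\kappa,\qquad(1-\kappa)^2b\leq z^*z\leq b,\qquad\text{and hence}\qquad\||z|-b^{1/2}\|\leq\kappa.\]
Let $z=v|z|$ be the polar decomposition. Conjugation by $v$ is an isomorphism from $\her(b)=\her(z^*z)$ onto $\her(zz^*)\subseteq\her(c)$, and $\|vb^{1/2}-b^{1/2}\|\leq2\kappa$. Thus $\varphi'=vb^{1/2}\pi(\cdot)b^{1/2}v^*$ is c.p.c.\ of order zero, and $\|\varphi'-\varphi\|\leq4\kappa+\eta\leq6\delta^{1/2}$.
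\end{proof}

\begin{lemma}\label{lem:defect}
Let $c,c_1,c_2,\dots$ denote positive contractions in an $A$-algebra $C$.
\begin{enumerate}
\item[(i)] If $(E,\psi,\varphi)$ is $\delta$-accurate, $c$ commutes with $\varphi(E)$, and $e_\eta(\varphi(1))c=c$, then $\Delta(c)\leq\delta/\eta$.
\item[(ii)] If $c_1c_2=0$, then $\Delta(c_1+c_2)\leq7\Delta(c_1)^{1/2}+7\Delta(c_2)^{1/2}$.
\item[(iii)] If $f_1,\dots,f_m$ are pairwise orthogonal central positive contractions with $f_jc_j=c_j$, then $\Delta(\sum_jc_j)\leq\max_j\Delta(c_j)$.
\item[(iv)] If $\bar c\in C_\infty$ is the class of $(c_n)_n$, then $\limsup_n\Delta(c_n)\leq\Delta(\bar c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $u=\varphi(1)$. The map $\varphi'=\varphi(\cdot)g_\eta(u)c$ is completely positive of order zero, and $\varphi'(1)=c$. Moreover, $\varphi'\psi(a)-ac=(\varphi\psi(a)-au)g_\eta(u)c$.

(ii) We may assume $\Delta(c_j)<\delta_j\leq1$ for $j=1,2$. Choose triples witnessing this. Since $1\in F$, Lemma \ref{lem:move} moves their order zero maps into the orthogonal subalgebras $\her(c_j)$. The direct sum of the new triples is a triple, with error at most $\sum_j(\delta_j+6\delta_j^{1/2})$.

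(iii) Given triples for the $c_j$, use $\bigoplus_j\psi_j$ and $\sum_jf_j\varphi_j$. The error is $\sum_jf_j(\varphi_j\psi_j(a)-ac_j)$, whose norm is the largest norm of a summand.

(iv) Lift the order zero map of a triple from $C_\infty$ to $\ell^\infty(C)$.
\end{proof}

\subsection{Changing sign in $\ZZ$.}
A path from a negative scalar to a positive scalar must pass through $0$. In $\ZZ$, an element of full spectrum can change sign while its absolute value hardly moves. This will let us stop using one approximation and start using another within a single color.

\begin{lemma}\label{lem:cut}
Let $k\in\ZZ$ be a positive contraction with spectrum $[0,1]$, and let $\eta>0$. There are an isomorphism $\gamma\colon\ZZ\otimes\ZZ\to\ZZ$ and a continuous path $y\colon[0,3]\to\ZZ$ of self-adjoint contractions such that $y\leq0$ on $[0,1]$, $y\geq0$ on $[2,3]$, and
\[\|\gamma(k\otimes|y(s)|)-k\|<\eta\quad\text{for all }s\in[0,3].\]
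\end{lemma}

\begin{proof}
Fix an integer $L>2/\eta$. Put $r_l=\min\{(l-1)/L,1\}$ and $D_n=\diag(r_1,\dots,r_n)\in M_n$. Let $S_n$ be the set of self-adjoint contractions $Y\in M_n$ with $\||Y|-D_n\|\leq1/L$. We first join $-D_n$ to $D_n$ inside $S_n$.

Consider the matrices $\diag(\epsilon_1r_1,\dots,\epsilon_nr_n)$ with signs $\epsilon_l=\pm1$. Changing $\epsilon_1$ has no effect, since $r_1=0$. Two adjacent opposite signs can be exchanged within $S_n$ by the following moves in the corresponding $2\times2$ block:
\[\diag(\epsilon r_l,-\epsilon r_{l+1})\ \leadsto\ \diag(\epsilon r_l,-\epsilon r_l)\ \leadsto\ \diag(-\epsilon r_l,\epsilon r_l)\ \leadsto\ \diag(-\epsilon r_l,\epsilon r_{l+1}).\]
The outer moves are linear. The middle one is conjugation by rotations, along which the absolute value is constant. Creating plus signs in the first position and moving them to the right, we obtain a path $Y_n\colon[0,3]\to S_n$ that equals $-D_n$ on $[0,1]$ and $D_n$ on $[2,3]$.

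Let $\Phi_n$ be as in Section \ref{subsec:Z}. The functional $\tau\circ\Phi_n$ is a trace on $M_n$, and the normalized trace of $D_n$ tends to $1$. Hence $\tau(\Phi_n(D_n))\to1$, and so $\tau(\Phi_n(D_n)^p)\to1$ for all $p$. Fix an isomorphism $\gamma_0\colon\ZZ\otimes\ZZ\to\ZZ$ and apply Lemma \ref{lem:orbits} to $k_n=\gamma_0(k\otimes\Phi_n(D_n))$. For some $n$ and some unitary conjugate $\gamma$ of $\gamma_0$ we get $\|\gamma(k\otimes\Phi_n(D_n))-k\|<\eta/2$. Take $y=\Phi_n\circ Y_n$, and recall that $|y(s)|=\Phi_n(|Y_n(s)|)$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $B$ be separable and unital with $\dr B\leq1$, and let $k\in\ZZ$ be a positive contraction with spectrum $[0,1]$. Then there are triples $(Q_n,\rho_n,\lambda_n)$ from $B$ to $B\otimes\ZZ$ with $\lambda_n\rho_n(b)\to b\otimes k$ for all $b\in B$.
\end{lemma}

\begin{proof}
It suffices to show $\Delta(1\otimes k)=0$ when $A=B$ and $F$ is arbitrary. Fix $\eta>0$ and take $\gamma,y$ from Lemma \ref{lem:cut}. Define orthogonal positive contractions $f_\pm\in C([0,1])\otimes\ZZ$ by $f_\pm(r)=\gamma(k\otimes y(3r)_\pm)$. Then $f_+$ vanishes on $[0,\frac13]$ and $f_-$ vanishes on $[\frac23,1]$. For a positive contraction $u\in B$, functional calculus in the first factor gives $f_\pm(u)\in C^*(1,u)\otimes\ZZ$, and $\|f_+(u)+f_-(u)-1\otimes k\|\leq\eta$.

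Lemma \ref{lem:triples} gives two $\delta$-accurate triples whose elements $u_i=\varphi_i(1)$ satisfy $\|u_0+u_1-1\|<\delta$. By Lemma \ref{lem:defect}(i),
\[\Delta(f_+(u_0))\leq3\delta\qquad\text{and}\qquad\Delta(f_-(1-u_1))\leq3\delta.\]
Since $f_-$ is fixed, $\|f_-(u_0)-f_-(1-u_1)\|\to0$ as $\delta\to0$. Lemma \ref{lem:defect}(ii) now shows that $\Delta(f_+(u_0)+f_-(u_0))\to0$. Hence $\Delta(1\otimes k)\leq\eta$.
\end{proof}

\subsection{Merging a fine approximation with a coarse one.}
Given one color of an approximation, we divide $1\otimes k$ into a part that this color can absorb and a part that stays away from it.

\begin{lemma}\label{lem:split}
Let $B$ be a separable $A$-algebra with $\dr B\leq1$, and let $k\in\ZZ$ be a positive contraction with spectrum $[0,1]$. Let $(E,\psi,\varphi)$ be a $\delta$-accurate triple from $A$ to $B$, put $u=\varphi(1)$, and let $0<\eta<1$. Identify $B$ with $B\otimes1$. There are positive contractions $k_n',k_n''\in B\otimes\ZZ$ whose classes $k',k''\in(B\otimes\ZZ)_\infty$ satisfy
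\begin{enumerate}
\item[(i)] $k'+k''=1\otimes k$, $k'k''=0$ and $(u-\eta)_+k''=0$;
\item[(ii)] $k'$ commutes with $\varphi(E)$, and $e_\eta(u)k'=k'$;
\item[(iii)] $\limsup_n\Delta(k_n'')\leq\delta/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(Q_n,\rho_n,\lambda_n)$ from Lemma \ref{lem:cone} and put $Q=\prod_nQ_n$. We obtain a u.c.p.\ map $\rho\colon B\to Q$ and a c.p.c.\ order zero map $\lambda\colon Q\to(B\otimes\ZZ)_\infty$ with $\lambda\rho(b)=b\otimes k=b\lambda(1)$. Write $\lambda=\lambda(1)\pi(\cdot)$. For $b\in B$ and $w\in Q$ we have $b\lambda(w)=\lambda(\rho(b))\pi(w)$. Together with the adjoint identity, this gives
\begin{equation}\label{eq:module}
b\lambda(w)=\lambda(\rho(b)w),\qquad\lambda(w)b=\lambda(w\rho(b)).
\end{equation}
In particular $\lambda(\rho(b)\rho(b'))=\lambda(\rho(bb'))$. So $\rho$ is a unital $*$-homomorphism modulo the ideal $K=\ker\lambda$.

Thus $\rho\varphi$ has order zero modulo $K$. Lift it to a c.p.c.\ order zero map $\varphi'\colon E\to Q$ and put $u'=\varphi'(1)=(u'_n)_n$. Then $f(u')\equiv\rho(f(u))$ modulo $K$ for all $f\in C([0,1])$. Let $p_n\in Q_n$ be the spectral projection of $u_n'$ for $[\eta,1]$, and put $q_n=1-p_n$, $p=(p_n)$, $q=(q_n)$. Then $p$ commutes with $\varphi'(E)$, $e_\eta(u')p=p$, and $(u'-\eta)_+q=0$. Define
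\[k_n'=\lambda_n(p_n),\qquad k_n''=\lambda_n(q_n).\]
Statements (i) and (ii) follow from \eqref{eq:module}.

For (iii), let $a\in F$. Since $F=F^*$, we have $\|ua-\varphi\psi(a)\|\leq\delta$. Also $p\,g_\eta(u')\varphi'(\psi(a))\,q=0$. Therefore, modulo $K$,
\[p\rho(a)q=p\,g_\eta(u')u'\rho(a)\,q\equiv p\,g_\eta(u')\,\rho\big(ua-\varphi\psi(a)\big)\,q,\]
and the right side has norm at most $\delta/\eta$. By \eqref{eq:module},
\[\|ak''-\lambda(q\rho(a)q)\|=\|\lambda(p\rho(a)q)\|\leq\delta/\eta.\]
The triples $(q_nQ_nq_n,\ q_n\rho_n(\cdot)q_n,\ \lambda_n)$, precomposed with $A\to B$, now give (iii).
\end{proof}

\section{Gluing along $\ZZ$-stable Fibers}\label{sec:gluing}

We first treat a one-dimensional base. We cut it at fibers with property (Z) and insert a bridge at each cut. Along a bridge, the approximation from the left fades into the two colors $k$ and $1-k$. These change sign, and then fade into the approximation from the right.

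\begin{thm}\label{thm:gluingR}
Let $A$ be separable and unital, $t\in A$ central and self-adjoint, and $d\geq1$. Suppose that $\dr A_x\leq d$ for all $x\in\R$, and that $A_x$ has property (Z) for a dense set of $x\in\R$. Then $\dr A\leq d$.
\end{thm}

\begin{proof}
Fix $F$ as in Section \ref{sec:onecolor} and $\delta,\eta\in(0,1)$. For each $x$, apply Lemma \ref{lem:triples}(ii) to $A_x$ and lift the order zero maps to $A$. By upper semicontinuity, the estimates persist on an open interval around $x$.

By compactness we can choose $x_0<\dots<x_{m+1}$ such that the spectrum of $t$ lies in $(x_0,x_{m+1})$, each $A_{x_j}$ has property (Z), and each $J_j=[x_j,x_{j+1}]$ lies in one of these open intervals. Multiply the corresponding order zero maps by a function of $t$ with values in $[0,1]$ that equals $1$ on $J_j$ and is supported in that interval. This gives $\delta$-accurate triples $(E_{ij},\psi_{ij},\varphi_{ij})$ from $A$ to $A$, for $0\leq i\leq d$ and $0\leq j\leq m$. Put $u_{ij}=\varphi_{ij}(1)$ and $v_{ij}=(u_{ij}-\eta)_+$. Then
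\begin{equation}\label{eq:local}
\Big\|\Big(\sum_{i=0}^dv_{ij}-1\Big)_x\Big\|\leq\delta+(d+1)\eta\quad\text{for }x\in J_j.
\end{equation}

Let $T$ be the $C^*$-algebra of tuples $(a_0,f_1,a_1,\dots,f_m,a_m)$ with $a_j\in A_{J_j}$ and $f_j\in C([0,3],A_{x_j}\otimes\ZZ)$, subject to
\[f_j(0)=(a_{j-1})_{x_j}\otimes1,\qquad f_j(3)=(a_j)_{x_j}\otimes1.\]
We call the coordinate $f_j$ the \emph{$j$th bridge}. Sending $a$ to its restrictions, with constant bridges, makes $T$ an $A$-algebra in which $t$ is central. We proceed in three claims.

\begin{claim}\label{claim:back}
If triples $(E_i,\psi_i,\varphi_i)_{i=0}^d$ from $A$ to $T$ satisfy $\|\sum_i\varphi_i\psi_i(a)-a\|<\varepsilon$ for $a\in F$, then so do some triples from $A$ to $A$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:back}]
Define $T_0$ like $T$, with $\C$ in place of $\ZZ$. Choose isomorphisms $\alpha_{j,n}\colon A_{x_j}\otimes\ZZ\to A_{x_j}$ with $\alpha_{j,n}(b\otimes1)\to b$. Let $\beta_n\colon T\to T_0$ keep each $a_j$ and replace a bridge $f_j$ with endpoints $b\otimes1$ and $b'\otimes1$ by
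\[s\mapsto\alpha_{j,n}(f_j(s))+(1-\tfrac s3)\big(b-\alpha_{j,n}(b\otimes1)\big)+\tfrac s3\big(b'-\alpha_{j,n}(b'\otimes1)\big).\]
The correction terms tend to $0$, so $(\beta_n)$ defines a $*$-homomorphism $T\to(T_0)_\infty$ of $A$-algebras. Compose the $\varphi_i$ with it, lift, and take a large coordinate. This gives triples from $A$ to $T_0$ with the same estimate.

There is a surjective $*$-homomorphism $C([0,3m],A)\to T_0$ that sends $f$ to the tuple with $a_j=f(3j)_{J_j}$ and $f_j(s)=f(3j-3+s)_{x_j}$. Lift the order zero maps along it to maps $\widetilde\varphi_i$. The upper semicontinuous function
\[(x,s)\mapsto\max_{a\in F}\Big\|\Big(\sum_i\widetilde\varphi_i(\psi_i(a))(s)-a\Big)_x\Big\|\]
is less than $\varepsilon$ on the compact staircase
\[\Gamma=\bigcup_{j=0}^m\big(J_j\times\{3j\}\big)\ \cup\ \bigcup_{j=1}^m\big(\{x_j\}\times[3j-3,3j]\big),\]
hence on a neighborhood of $\Gamma$. That neighborhood contains the graph of a continuous function $r\colon[x_0,x_{m+1}]\to[0,3m]$. As $t$ is central, $g\otimes a\mapsto g(r(t))a$ defines a $*$-homomorphism $C([0,3m],A)\to A$. It sends $f$ to an element whose image in $A_x$ is $f(r(x))_x$. Composing the $\widetilde\varphi_i$ with it proves the claim.
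\end{proof}

Next we build a partition of unity in $T$. On $[0,3]$ put $\ell(s)=(1-s)_+$ and $\omega(s)=\min\{s,1,3-s\}$, so that $\ell(s)+\omega(s)+\ell(3-s)=1$. Let $\chi_j\in T$ be the central element that equals $1$ over $J_j$, $\ell(3-s)$ on bridge $j$, $\ell(s)$ on bridge $j+1$, and $0$ elsewhere.

Fix a positive contraction $k_0\in\ZZ$ with spectrum $[0,1]$ and put $k_1=1-k_0$. For $i=0,1$, take $\gamma_i,y_i$ from Lemma \ref{lem:cut} for $k_i$ and $\eta$. For $z\in A_{x_j}\otimes\ZZ$, let $W_{ij}^\pm(z)\in T$ be supported on bridge $j$, where it is given by
\[s\mapsto\omega(s)\,(\id\otimes\gamma_i)\big(z\otimes y_i(s)_\pm\big).\]
Each $W^\pm_{ij}$ is a c.p.c.\ order zero map and an $A$-bimodule map. Consequently,
\begin{equation}\label{eq:W}
\Delta(W_{ij}^\pm(z))\leq\Delta(z)\quad\text{for positive contractions }z.
\end{equation}
Define
\[c_{ij}=\chi_jv_{ij}+W^+_{ij}(1\otimes k_i)+W^-_{i,j+1}(1\otimes k_i),\qquad c_i=\sum_{j=0}^mc_{ij}.\]
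Here and below, a term $W^\pm_{ij}$ is omitted if $i\geq2$ or $j\in\{0,m+1\}$.

\begin{claim}\label{claim:partition}
For fixed $i$, the $c_{ij}$ are pairwise orthogonal positive contractions. Moreover, $\|\sum_ic_i-1\|\leq\delta+(d+1)\eta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:partition}]
They are positive contractions because $\ell+\omega\leq1$. Only $c_{i,j-1}$ and $c_{ij}$ can be nonzero on bridge $j$. There the first vanishes on $[2,3]$ and the second on $[0,1]$, while on $[1,2]$ they are orthogonal because $y_i(s)_-y_i(s)_+=0$.

Over $J_j$ the estimate is \eqref{eq:local}. On bridge $j$, the sum $\sum_ic_i$ is the convex combination, with weights $\ell(s)$, $\omega(s)$, $\ell(3-s)$, of
\[\sum_i(v_{i,j-1})_{x_j}\otimes1,\qquad1\otimes\sum_{i=0}^1\gamma_i(k_i\otimes|y_i(s)|),\qquad\sum_i(v_{ij})_{x_j}\otimes1.\]
The outer terms are controlled by \eqref{eq:local}, and the middle one is within $2\eta$ of $1$.
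\end{proof}

\begin{claim}\label{claim:defect}
$\Delta(c_i)\leq53(\delta/\eta)^{1/4}$ for every $i$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:defect}]
Fix $i$ and $j$. If $i\leq1$, apply Lemma \ref{lem:split} to $k_i$ and to the images of $(E_{ij},\psi_{ij},\varphi_{ij})$ in $A_{x_j}$ and in $A_{x_{j+1}}$. Call the resulting sequences $k_n',k_n''$ and $l_n',l_n''$, respectively. Put
\[c_n'=\chi_jv_{ij}+W_{ij}^+(k_n')+W_{i,j+1}^-(l_n'),\qquad c_n''=W_{ij}^+(k_n'')+W_{i,j+1}^-(l_n'').\]
These are positive contractions. By Lemma \ref{lem:split}(i), $c_n'+c_n''\to c_{ij}$ and $c_n'c_n''\to0$.

By Lemma \ref{lem:split}(ii), the class of $(c_n')$ in $T_\infty$ commutes with $\varphi_{ij}(E_{ij})$ and is fixed by multiplication by $e_\eta(u_{ij})$. So $\limsup_n\Delta(c_n')\leq\delta/\eta$ by Lemma \ref{lem:defect}(i) and (iv). The two summands of $c_n''$ lie over different values of $t$. So $\limsup_n\Delta(c_n'')\leq\delta/\eta$ by Lemma \ref{lem:split}(iii), \eqref{eq:W} and Lemma \ref{lem:defect}(iii).

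The positive and negative parts of $c_n'-c_n''$ are orthogonal, and their distances to $c_n'$ and $c_n''$ tend to $0$. Lemma \ref{lem:defect}(ii) therefore gives $\Delta(c_{ij})\leq14(\delta/\eta)^{1/2}$.

Finally, $f(t)c_{ij}=c_{ij}$ whenever $f=1$ on $J_j$, and the intervals $J_j$ with $j$ even are pairwise disjoint. By Lemma \ref{lem:defect}(iii), the same bound holds for the defect of $\sum_{j\text{ even}}c_{ij}$, and likewise for $\sum_{j\text{ odd}}c_{ij}$. These two sums are orthogonal. Lemma \ref{lem:defect}(ii) finishes the proof, since $14^{3/2}<53$.
\end{proof}

By Claims \ref{claim:partition} and \ref{claim:defect}, the hypothesis of Claim \ref{claim:back} holds for every
\[\varepsilon>53(d+1)(\delta/\eta)^{1/4}+\delta+(d+1)\eta.\]
Choosing first $\eta$ and then $\delta$ makes the right side arbitrarily small. Lemma \ref{lem:triples} gives $\dr A\leq d$.
\end{proof}

\begin{thm}\label{thm:gluingX}
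Let $X$ be a finite-dimensional compact metrizable space and $A$ a separable unital $C(X)$-algebra.
\begin{enumerate}
\item[(i)] If every fiber has property (Z), then so does $A$.
\item[(ii)] Let $d\geq1$. If every fiber has decomposition rank at most $d$ and all but countably many fibers have property (Z), then $\dr A\leq d$.
\end{enumerate}
\end{thm}

\begin{proof}
Embed $X$ in $\R^m$ and let $t_1,\dots,t_m\in A$ be the images of the coordinate functions. We induct on $m$, the case $m=0$ being trivial. Let $B_x$, for $x\in\R$, be the fibers of $A$ with respect to $t_1$. The fibers of $B_x$ with respect to $t_2,\dots,t_m$ are the algebras $A_{(x,x')}$ with $x'\in\R^{m-1}$.

In (i), every $B_x$ has property (Z) by induction. Apply Theorem \ref{thm:HRW}, and Theorem \ref{thm:gluingR} with $d=1$. In (ii), $\dr B_x\leq d$ for all $x$ by induction, and $B_x$ has property (Z) for all but countably many $x$ by (i). Apply Theorem \ref{thm:gluingR}.
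\end{proof}

\section{Proof of the main result}\label{sec:main}

The upper bound is proved by induction on the Hirsch length, decomposing over central characters as in \cite{EM18,EGM19}. The new ingredient is Theorem \ref{thm:gluingX}, which prevents the bound from growing at each step. For the lower bound we induce representations along generic orbits, as in \cite{CLMW25,GKM26}, and obtain a homogeneous quotient of large dimension.

\subsection{The upper bound.}
In this subsection $G$ is finitely generated and virtually nilpotent, $N\unlhd G$ is torsion-free nilpotent of finite index, and $B$ is a quotient of $C^*(G)$.

Let $Y\leq Z(N)$ be normal in $G$. Then $G$ acts on $\wh Y$ through the finite group $G/N$. The algebra $C^*(Y)^G=C(\wh Y/G)$ is central in $C^*(G)$, so $B$ is a $C(\wh Y/G)$-algebra. The base is finite-dimensional: the dense subalgebra $\C[Y]^G$ is finitely generated by Noether's theorem, so $\wh Y/G$ embeds in a Euclidean space. Write $G_\chi\supseteq N$ for the stabilizer of $\chi\in\wh Y$.

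\begin{lemma}\label{lem:fiber}
The fiber of $B$ at the orbit of $\chi$ is a matrix algebra over a $C^*$-algebra $B_\chi$ that is generated by a unitary representation $\pi$ of $G_\chi$ with $\pi|_Y=\chi\cdot1$. In particular, $B_\chi$ is a quotient of $C^*(G_\chi/\ker\chi)$.
\end{lemma}

\begin{proof}
The map from $C(\wh Y)$ to the fiber factors through the functions on the orbit of $\chi$. So the fiber contains projections $p_{\chi'}$, indexed by the orbit, that sum to $1$ and satisfy $u_gp_{\chi'}u_g^*=p_{g\cdot\chi'}$. Hence it is a matrix algebra over the corner $B_\chi$ cut out by $p_\chi$. As $p_\chi u_gp_\chi=0$ for $g\notin G_\chi$, this corner is generated by the elements $\pi(g)=p_\chi u_g$ with $g\in G_\chi$.
\end{proof}

The following is a special case of known results on inclusions of finite index. We include a short proof.

\begin{lemma}\label{lem:semisimple}
Let $C\subseteq D$ be a unital inclusion of $C^*$-algebras with $C$ simple. Suppose that $D=\sum_{l=1}^nCw_l$ for unitaries $w_l$ normalizing $C$. Then $D$ is a finite direct sum of simple $C^*$-algebras.
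\end{lemma}

\begin{proof}
Each $Cw_l$ is an algebraically simple $C$-bimodule, so $D$ is a semisimple bimodule of finite length. A closed ideal $I$ of $D$ is therefore isomorphic to a finite direct sum of bimodules $Cw_l$. In particular, $I=\sum_lDb_l$ for finitely many $b_l\in I$. Put $b=\sum_lb_l^*b_l$. Writing $b^{1/4}=\sum_ld_lb_l$ shows that $b^{1/2}\leq\kappa b$ for some constant $\kappa$. So $0$ is not a limit point of the spectrum of $b$, and the support projection of $b$ is a unit for $I$. Thus every ideal is a direct summand, and finite length gives the conclusion.
\end{proof}

\begin{prop}\label{prop:nofd}
If $B$ has no finite-dimensional representations, then $B$ has property (Z).
\end{prop}

\begin{proof}
We induct on $h(G)$. If $h(G)=0$, then $B=0$. Otherwise take $Y=Z(N)$. By Theorem \ref{thm:gluingX}(i) and Lemma \ref{lem:fiber}, it suffices to show that every nonzero $B_\chi$ has property (Z). Note that $B_\chi$ has no finite-dimensional representations.

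If $\chi$ is not faithful, then $\ker\chi$ is infinite. So $h(G_\chi/\ker\chi)<h(G)$ and the induction hypothesis applies.

If $\chi$ is faithful, then $C=C^*(\pi(N))$ is simple by Theorem \ref{thm:known}(iii). We have $B_\chi=\sum_gC\pi(g)$, where $g$ runs over coset representatives of $N$ in $G_\chi$. By Lemma \ref{lem:semisimple}, $B_\chi$ is a finite direct sum of simple algebras. Each summand is infinite-dimensional, and has finite decomposition rank by Theorem \ref{thm:known}(i). Now apply Theorem \ref{thm:simple}.
\end{proof}

\begin{prop}\label{prop:upper}
$\dr B\leq\max\big\{1,\ \min\{\fd(B),\vb(G)\}\big\}$.
\end{prop}

\begin{proof}
Call the right side $d$ and induct on $h(G)$. If $N$ is abelian, then $\vb(G)=h(G)$, and the inequality follows from Theorems \ref{thm:winter} and \ref{thm:known}(ii). Otherwise $Y=Z(N)\cap[N,N]$ is a nontrivial free abelian group of finite rank, and it is normal in $G$. Let $\chi\in\wh Y$.

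If $B_\chi$ has an $n$-dimensional representation, then $\chi^n=1$, because the determinant is trivial on $[N,N]$. So when $\chi$ has infinite order, $B_\chi$ has property (Z) by Proposition \ref{prop:nofd}. This covers all but countably many $\chi$.

If $\chi$ has finite order, then $\ker\chi$ is infinite, so $h(G_\chi/\ker\chi)<h(G)$. Also $\vb(G_\chi/\ker\chi)\leq\vb(G)$ and $\fd(B_\chi)\leq\fd(B)$. By induction, $\dr B_\chi\leq d$. Theorem \ref{thm:gluingX}(ii) now gives $\dr B\leq d$.
\end{proof}

\subsection{The lower bound.}
This half of the argument needs no nilpotency.

\begin{prop}\label{prop:lower}
Let $G$ be a countable group and $\sigma\in Z^2(G,\T)$. If $C^*(G,\sigma)$ has a finite-dimensional representation, then $\dimnuc C^*(G,\sigma)\geq\vb(G)$.
\end{prop}

\begin{proof}
Let $H\leq G$ have finite index. We show $\dimnuc C^*(G,\sigma)\geq b_1(H)$, and may assume that $H$ is normal. Let $L\supseteq H$ be the kernel of the action of $G$ on $H_{ab}\otimes\Q$. The space $L_{ab}\otimes\Q$ is the space of $L/H$-coinvariants of $H_{ab}\otimes\Q$, so the two are isomorphic as $G$-modules. Hence the quotient $\Lambda$ of $L_{ab}$ by its torsion has rank $b_1(H)$, and $G/L$ acts faithfully on it. The dual $\wh\Lambda$ is a compact connected metrizable group of dimension $b_1(H)$. We view its elements as characters of $L$.

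Choose a finite-dimensional irreducible $\sigma$-representation $\pi$ of $L$, and put $(g\cdot\pi)(u_l)=\pi(u_g^*u_lu_g)$. Let $R\ni1$ be a set of coset representatives of $L$ in $G$. For $g\in R$ the set
\[S_g=\{\zeta\in\wh\Lambda\colon g\cdot\pi\simeq\zeta\pi\}\]
is finite, since each of its elements occurs in the finite-dimensional representation $(g\cdot\pi)\otimes\overline\pi$. Moreover, $g\cdot(\chi\pi)\simeq\chi'\pi$ if and only if $\chi'(g\cdot\chi)^{-1}\in S_g$.

For $g\in R\setminus\{1\}$, the endomorphism $\chi\mapsto\chi(g\cdot\chi)^{-1}$ of $\wh\Lambda$ is nontrivial. Its kernel is nowhere dense by connectedness, and hence so is the preimage of $S_g$. Choose a point outside these finitely many preimages. If $V$ is a small enough compact neighborhood of that point, then for all $\chi,\chi'\in V$,
\[\chi'(g\cdot\chi)^{-1}\notin S_g\quad(g\in R\setminus\{1\}),\qquad\chi'\chi^{-1}\notin S_1\setminus\{1\}.\]
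So the irreducible representations $g\cdot(\chi\pi)$, for $g\in R$ and $\chi\in V$, are pairwise inequivalent.

The induced $\sigma$-representation $\rho_\chi=\operatorname{ind}_L^G(\chi\pi)$ restricts to $\bigoplus_{g\in R}g\cdot(\chi\pi)$ on $L$, and $G$ permutes these summands transitively. Hence the $\rho_\chi$ with $\chi\in V$ are irreducible and pairwise inequivalent. Their matrix entries are continuous in $\chi$, so they define a $*$-homomorphism $C^*(G,\sigma)\to C(V,M_n)$, where $n=|R|\dim\pi$. It is surjective by the Stone--Weierstrass theorem for postliminal $C^*$-algebras \cite[11.1.6]{Dix77}. Finitely many translates of $V$ cover $\wh\Lambda$, so the sum theorem for covering dimension gives $\dim V=b_1(H)$.
\end{proof}

\subsection{Conclusion.}
Theorem \ref{thmA} is the case of the trivial cocycle in the next result.

\begin{thm}\label{thm:main}
Let $G$ be a countable group with a nilpotent subgroup $N$ of finite index, and let $\sigma\in Z^2(G,\T)$. If $C^*(G,\sigma)$ has a finite-dimensional representation, then
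\[\dimnuc C^*(G,\sigma)=\dr C^*(G,\sigma)=\vb(G)=b_1(N).\]
\end{thm}

\begin{proof}
The last equality is Lemma \ref{lem:vb}(i). By Proposition \ref{prop:lower}, it remains to show $\dr C^*(G,\sigma)\leq\vb(G)$ when $\vb(G)$ is finite. If $\vb(G)=0$, then $G$ is locally finite and $C^*(G,\sigma)$ is AF.

Otherwise write $G=\bigcup_nG_n$ as in Lemma \ref{lem:vb}(ii). Each $C^*(G_n,\sigma)$ has a finite-dimensional representation. Lemma \ref{lem:twist} and Proposition \ref{prop:upper} therefore give $\dr C^*(G_n,\sigma)\leq\vb(G)$. The algebra $C^*(G,\sigma)$ is the inductive limit of these algebras, so it satisfies the same bound.
\end{proof}

\section{Quotients, Twisted Algebras and Polycyclic Groups}

For finitely generated groups, the same arguments compute the dimension of every quotient of $C^*(G)$.

\begin{thm}\label{thm:quotients}
Let $G$ be finitely generated and virtually nilpotent, and let $B$ be a quotient of $C^*(G)$. Then $\dimnuc B=\dr B$. The common value is $0$ if $B$ is AF, and otherwise it is
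\[\max\Big\{1,\ \sup_n\dim\Prim_n(B)\Big\}.\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:upper}, $\fd(B)\leq\dimnuc B\leq\dr B\leq\max\{1,\fd(B)\}$. Both dimensions vanish exactly when $B$ is AF.
\end{proof}

\begin{thm}\label{thm:twisted}
Let $G$ be finitely generated and virtually nilpotent, and let $\sigma\in Z^2(G,\T)$.
\begin{enumerate}
\item[(i)] If $[\sigma]$ has finite order, then $\dimnuc C^*(G,\sigma)=\dr C^*(G,\sigma)=\vb(G)$.
\item[(ii)] If $[\sigma]$ has infinite order, then $C^*(G,\sigma)$ is $\ZZ$-stable. Both dimensions are $0$ if it is AF, and $1$ otherwise.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Lemma \ref{lem:twist} with Theorem \ref{thm:main} for (i), and with Proposition \ref{prop:nofd} for (ii).
\end{proof}

Both values occur in (ii). An irrational rotation algebra is not AF, while its crossed product by the flip is \cite{BK92}.

For finitely generated virtually abelian groups, the classes of finite order are the rational classes of \cite{GKM26}. So the next corollary confirms the expectation expressed there. It also shows that, among finitely generated virtually nilpotent groups, the formula of \cite{CLMW25} holds only for the virtually abelian ones.

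\begin{cor}\label{cor:hirsch}
Let $G$ be finitely generated and virtually nilpotent, and let $\sigma\in Z^2(G,\T)$. Then $\dimnuc C^*(G,\sigma)\leq h(G)$. Equality holds if and only if $G$ is virtually abelian and $[\sigma]$ has finite order.
\end{cor}

\begin{proof}
If $[\sigma]$ has finite order, use Theorem \ref{thm:twisted}(i) and Lemma \ref{lem:vb}(iii). If $h(G)\leq1$, then $G$ has a cyclic subgroup of finite index. On that subgroup $\sigma$ is a coboundary, so induction produces a finite-dimensional $\sigma$-representation of $G$. Hence a class of infinite order forces $h(G)\geq2$, and Theorem \ref{thm:twisted}(ii) gives strict inequality.
\end{proof}

Table \ref{tab:values} lists some values given by Theorem \ref{thmA}. Our last result shows that the theorem does not extend to polycyclic groups, even metabelian ones.

\begin{prop}\label{prop:polycyclic}
Let $M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $G_n=(\Z^2)^{n+1}\rtimes\Z$, where the generator acts by $M$ on each factor. Then $\vb(G_n)=1$, while $\dimnuc C^*(G_n)\geq2n=h(G_n)-3$.
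\end{prop}

\begin{proof}
Every subgroup of finite index contains $(l\Z^2)^{n+1}\rtimes l\Z$ for some $l\geq1$. This group has $b_1=1$, because $M^l-1$ is invertible over $\Q$. Hence $\vb(G_n)=1$.

We have $C^*(G_n)=C(\T^2\times\T^{2n})\rtimes\Z$, with action generated by $M$ on each copy of $\T^2=\R^2/\Z^2$. Let $\xi\in\R^2$ be the point on the expanding eigenline of $M$ for which $\xi-(1,0)$ lies on the contracting eigenline. Both lines have irrational slope, so the image $x$ of $\xi$ in $\T^2$ is nonzero. Also $M^lx\to0$ as $l\to\pm\infty$. Thus $x$ is not periodic, and it is isolated in the compact invariant set $X=\{0\}\cup\{M^lx\colon l\in\Z\}$.

The algebra $C(X\times\T^{2n})\rtimes\Z$ is a quotient of $C^*(G_n)$. The clopen set $\{x\}\times\T^{2n}$ is disjoint from all of its nontrivial translates. So its indicator function cuts out a corner isomorphic to $C(\T^{2n})$, which has nuclear dimension $2n$.
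\end{proof}

\begin{rmk}
Two questions are left open. First, we do not know whether $\dimnuc C^*(G)\leq h(G)$ for every virtually polycyclic group. Our method does not reach this, since such groups can have infinite decomposition rank \cite{EW24}. Second, for groups that are not finitely generated, we have computed the dimension of $C^*(G,\sigma)$ only when it has a finite-dimensional representation.
\end{rmk}

\begin{table}[h]
\begin{tabular}{|l||c|c|}\hline
$G$ & $h(G)$ & $\dimnuc C^*(G)=\dr C^*(G)$\\\hline\hline
virtually $\Z^r$ \cite{CLMW25} & $r$ & $r$\\\hline
Heisenberg group $H_{2n+1}(\Z)$ & $2n+1$ & $2n$\\\hline
rational Heisenberg group $H_3(\Q)$ & $3$ & $2$\\\hline
upper unitriangular matrices $UT_n(\Z)$ & $n(n-1)/2$ & $n-1$\\\hline
$\Z^n\rtimes\Z$, one unipotent Jordan block & $n+1$ & $2$\\\hline
free $2$-step nilpotent of rank $r$ & $r(r+1)/2$ & $r$\\\hline
\end{tabular}
\vspace{.1in}
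\caption{Hirsch length compared with nuclear dimension.}
\label{tab:values}
\end{table}

\end{document}
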